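\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Act}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\sT}{\mathsf T}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\hW}{\widehat W}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\HGr}{HGr}
\DeclareMathOperator{\Bot}{Bot}
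\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Linearized Contact Homology Without Transversality]{Linearized Contact Homology And Equivariant Symplectic Homology Without Transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the linearized contact homology of any Liouville domain, defined with any choice of Pardon's virtual counts, is isomorphic to its positive $S^1$-equivariant symplectic homology over $\Q$. The isomorphism respects the action filtration. This removes the transversality hypotheses from the isomorphism of Bourgeois-Oancea.
\end{abstract}

\maketitle

\section{Introduction}

A Liouville domain $W$ has two homology theories generated by the closed Reeb orbits on its boundary. One is linearized contact homology, which comes from the symplectic field theory of Eliashberg-Givental-Hofer \cite{EGH}. The other is the positive $S^1$-equivariant symplectic homology $SH^{+,S^1}(W)$ of Viterbo \cite{Vi}, which comes from Hamiltonian Floer theory.

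Bourgeois-Oancea \cite{BO09,BO17} proved that the two agree over $\Q$, provided that the relevant holomorphic planes and punctured cylinders are cut out transversely. This hypothesis includes multiply covered curves, so it is not a generic condition. At the time it was needed even to define linearized contact homology. A definition in general is now available through the work of Pardon \cite{P19} (see also Bao-Honda \cite{BH}).

\begin{itheorem}[Pardon]
Let $(W,\lambda)$ be a Liouville domain whose boundary contact form is non-degenerate. An admissible almost complex structure $J$ and a perturbation datum $\theta$ determine a differential on the contact dg-algebra of $\partial W$ and an augmentation of it. Thus they determine a linearized contact homology group $LCH(W;J,\theta)$.
\end{itheorem}

This theorem gives no means of computing the group. Chaidez \cite{Ch} showed that the collection of linearized homologies over all augmentations is a contact invariant. He also pointed out that this does not single out the member that belongs to a filling, nor show that it is independent of $(J,\theta)$ \cite[\S 3.2]{Ch}. As Zhou observes in \cite{Z26}, a comparison with Floer theory is one way around such problems. To our knowledge, the comparison has been proved only where virtual techniques can be avoided, for example below a suitable period threshold \cite{Z25}. Here we prove it in general.

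\begin{itheorem}[Main Theorem]\label{thm:main}
Let $(W,\lambda)$ be a Liouville domain of dimension $2n$ whose boundary contact form is non-degenerate. For every choice of $(J,\theta)$ there is an isomorphism
\[
LCH_*(W;J,\theta)\simeq SH^{+,S^1}_{*-n+3}(W;\Q)
\]
More precisely, there are isomorphisms between the parts of action less than $L$, for all $L\in(0,\infty]$ that are not periods of Reeb orbits, and they commute with the maps that increase $L$.
\end{itheorem}

There is no hypothesis on indices, on $c_1(W)$ or on $\pi_1(W)$. The isomorphisms respect free homotopy classes of loops in $W$ and the $\Z/2$-grading. They respect the $\Z$-grading if a trivialization of the canonical bundle is given.

It follows that $LCH(W;J,\theta)$ and its barcode do not depend on $(J,\theta)$, and that computations of $SH^{+,S^1}$ are also computations of linearized contact homology. Conversely, the contact dg-algebra of a contact manifold constrains the symplectic homology of all of its Liouville fillings. We do not claim that our isomorphism is canonical or that it commutes with cobordism maps. A treatment of dg-algebra homotopies for contact homology has been announced by Avdek, Bao, Dimitroglou Rizell and Zhou (see \cite{Av,ALZ}). No such homotopies are used here.

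As in \cite{BO09}, we count cylinders with a Reeb orbit at one end and a Hamiltonian orbit at the other. Three features of our setup make virtual counts of these cylinders manageable. First, we never stretch the neck. An a priori estimate keeps the Hamiltonian part of each curve in the completion of $W$, so Floer trajectories acquire no punctures and need no virtual perturbation. Second, the Hamiltonian is switched on abruptly along a circle. This gives a sharp action inequality that determines the leading term, in the manner of Abbondandolo-Schwarz \cite{AS}. Third, our chain map sends a Reeb orbit to the \emph{top} class of its finite-dimensional Borel construction. That class dies in $SH^{+,S^1}$, and we recover the theorem from the differential that kills it. This is a finite-dimensional form of the norm map from cyclic to negative cyclic homology (cf. \cite{Zhao}).

Section \ref{sec:algebra} contains two algebraic lemmas. Sections \ref{sec:contact} and \ref{sec:floer} state the results that we quote about virtual counts and Floer homology. Sections \ref{sec:hybrid} and \ref{sec:virtual} construct the chain map. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and applied in Section \ref{sec:applications}.

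\section{Homological Algebra}\label{sec:algebra}

All complexes are over $\Q$ and are homologically graded. Chain maps are homogeneous, possibly of non-zero degree. A \emph{filtered complex} is a complex $C$ with subcomplexes $0=F_0\subset F_1\subset\dots\subset F_k=C$, where $k$ is fixed. We write
\[
\HGr C=\bigoplus_i H(F_i/F_{i-1})
\]
A \emph{filtered equivalence} is a filtered chain map that induces an isomorphism on $\HGr$. By the five lemma it induces an isomorphism on each $H(F_i)$.

\begin{lemma}[Finite Models]\label{lem:finite}
Let $K$ be the colimit of a sequence of filtered chain maps $C^0\to C^1\to\cdots$ and suppose that $\HGr K$ is finite-dimensional. Then for some $N$ there is a filtered chain map $K_0\to C^N$ whose composition with $C^N\to K$ is a filtered equivalence.
\end{lemma}

\begin{proof}
We build a filtered equivalence $\phi:K_0\to K$ with $K_0$ finite-dimensional. Suppose that this has been done up to $F_{i-1}$. Choose chains $c_l\in F_iK$ that represent a basis of $H(F_iK/F_{i-1}K)$. After changing $c_l$ by an element of $F_{i-1}K$, we have $\partial c_l=\phi(y_l)$ for a cycle $y_l\in F_{i-1}K_0$. Adjoin generators $x_l$ with $\partial x_l=y_l$ and $\phi(x_l)=c_l$. This defines $F_iK_0$. The map $\phi$ involves finitely many elements and relations, so it lifts to some $C^N$.
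\end{proof}

\begin{lemma}[Truncations]\label{lem:truncation}
Let $V_1\to V_2\to\cdots$ and $V_1'\to V_2'\to\cdots$ be sequences of finite-dimensional graded vector spaces. If their truncations of every finite length are isomorphic, then the sequences are isomorphic, and so are their colimits.
\end{lemma}

\begin{proof}
In each degree, both sequences are direct sums of interval modules \cite{CB}. The multiplicity of each interval, finite or infinite, is determined by the ranks of the maps $V_i\to V_j$. These ranks agree by hypothesis.
\end{proof}

\section{Contact Homology}\label{sec:contact}

Fix $(W,\lambda)$ and $(J,\theta)$ as in Theorem \ref{thm:main}. Let $Y=\partial W$, with contact form $\alpha$, contact structure $\xi$ and Reeb field $R$. The completion is
\[
\hW=W\cup\big([1,\infty)_r\times Y\big)\qquad\text{with}\qquad\lambda=r\alpha\quad\text{and}\quad\sigma=\log r\quad\text{on the end}
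\]
The structure $J$ is tamed by $d\lambda$ and is cylindrical on some region $r\ge r_0$. That is, it is invariant under translation in $\sigma$, it sends $\partial_\sigma$ to $R$, and it restricts to a $d\alpha$-compatible structure on $\xi$. Replacing $(W,\lambda)$ by the isomorphic domain $(\{r\le r_0\},\lambda/r_0)$ changes no moduli space, so we assume that $r_0=1$.

\subsection{Linearized Complex}
Each good Reeb orbit $\gamma$ has an orientation line $\oo_\gamma$ in degree $\CZ(\gamma)+n-3$. The contact dg-algebra $A$ is the free graded-commutative $\Q$-algebra on these lines. Its differential counts genus zero curves in $\R\times Y$ with one positive end, and the augmentation $\epsilon:A\to\Q$ counts planes in $\hW$. The group $LCH(W;J,\theta)$ is the homology of
\[
LC=\ker\epsilon/(\ker\epsilon)^2
\]
This complex has one generator $\gamma-\epsilon(\gamma)$ for each good orbit, and its differential strictly lowers the period. The orbits of period less than $L$ generate a dg-subalgebra $A^L$, whose linearization is a subcomplex $LC^L\subset LC$.

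\subsection{Virtual Counts}
We need Pardon's construction in a form that allows new moduli spaces to be added to his.

{\bf Trees.} The moduli spaces of a cobordism are indexed by directed trees $\sT$ in which each vertex has one incoming edge \cite[\S 2]{P19}. Edges are labelled by orbits, and vertices by homotopy data that determine the index. A vertex is \emph{upper}, \emph{middle} or \emph{lower} according to whether it represents a curve in the positive symplectization, the cobordism or the negative symplectization. Upper and lower curves are taken modulo translation. Trees with only upper or only lower vertices are included. A morphism $\sT'\to\sT$ exhibits $\sT'$ as a \emph{degeneration} of $\sT$, and the \emph{subtrees} of $\sT$ are the pieces of its decompositions as a concatenation.

A degeneration has a stratified space of gluing parameters $G_{\sT'/\sT}$. Its coordinates are numbers $g_e\in(0,\infty]$ for the interior edges of $\sT'$ and, in a cobordism, heights $g_v\in(0,\infty]$ for the upper vertices. They satisfy
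\[
g_v=g_e+g_{v'}\qquad\text{for each edge $e:v\to v'$ with $v$ upper}
\]
where $g_{v'}=0$ if $v'$ is middle. Parameters that remain unglued in $\sT$ equal $\infty$. The stratification of this space is cell-like \cite[\S 3]{P19}.

\begin{definition}\label{def:system}
A \emph{moduli system} is a collection of compact Hausdorff spaces $\Mbar(\sT)$, indexed by a class of trees that is closed under passing to degenerations and subtrees, with the following properties. Trees with empty moduli space are discarded.
\begin{itemize}
\item[(M1)] $\Mbar(\sT)$ has finitely many strata, indexed by degenerations. The closed stratum of $\sT'$ is $\Mbar(\sT')/\Aut(\sT'/\sT)$. The space of a concatenation is the product of the spaces of its pieces, modulo rotation of the markers at the junctions. Passing to proper degenerations and subtrees terminates.
\item[(M2)] Each tree has a set of thickening data that is unchanged by degeneration. The thickening data of the subtrees of $\sT$ form an implicit atlas with cell-like stratification on $\Mbar(\sT)$, in the sense of \cite{P16} and \cite[\S 3]{P19}. These atlases are compatible with the strata and products in (M1).
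\item[(M3)] The atlases are oriented by $\oo_{\rm in}\otimes\oo_{\rm out}^\vee$, tensored with one copy of $\oo_\R^\vee$ for each upper or lower vertex, compatibly with gluing and with products.
\end{itemize}
\end{definition}

\begin{theorem}[Pardon {\cite[Thm 1.1 and \S 4]{P19}}]\label{thm:pardon}
A moduli system has a set of perturbation data with the following properties.
\begin{itemize}
\item[(a)] Each datum defines rational virtual counts of the spaces $\Mbar(\sT)$. A count vanishes if the space is empty or has non-zero virtual dimension. It is the signed count if the space is regular of dimension zero.
\item[(b)] The counts satisfy the master equations. For trees with one middle vertex, these are the matrix coefficients of the identity $\Phi\partial=\partial\Phi$, where $\Phi$ is the algebra map defined by the middle counts.
\item[(c)] Any datum for a subclass of trees that is closed under degenerations and subtrees extends to the whole system.
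\end{itemize}
\end{theorem}

\begin{remark}[On The Quotation]
Pardon states his theorem for moduli spaces of holomorphic buildings. Sections 2, 3 and 5 of \cite{P19} prove (M1)--(M3) for those spaces, and Section 4 deduces the theorem from these properties by homological algebra. We quote that deduction, as Moreno-Zhou do for rational SFT \cite[\S 3]{MZ}. A datum consists of compatible chain maps, one collection for each tree, with prescribed effect on homology. It is constructed by induction, and the step for $\sT$ extends arbitrary such maps from the proper degenerations and subtrees of $\sT$. Starting the induction from a given datum gives (c). This is how the surjectivity in \cite[Thm 1.1(ii)]{P19} is proved.
\end{remark}

\section{Equivariant Floer Homology}\label{sec:floer}

We next recall the Borel model for $SH^{+,S^1}$, following \cite[\S 2]{BO17} and \cite[\S 5]{GH}. Our conventions are $S^1=\R/\Z$, $d\lambda(X_H,\cdot)=-dH$ and
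\[
\Act_H(y)=\int y^*\lambda-\int H_t(y(t))\,dt
\]

{\bf Hamiltonians.} Fix a slope $a>0$ that is not a period, and let $T_1<\dots<T_k$ be the periods below $a$. Let $h$ be a smooth function that vanishes on $W$ and depends only on $r$ on the end, with $h''>0$ on $(1,2)$ and $h'=a$ on $[2,\infty)$. Define $r_i$ by $h'(r_i)=T_i$. A Reeb orbit $\gamma$ of period $T_i$ gives a circle of $1$-periodic orbits of $h$ in $\{r=r_i\}$, with action
\begin{equation}\label{eq:legendre}
\fa_i=T_ir_i-h(r_i)=\max_{r\ge1}\big(T_ir-h(r)\big)
\end{equation}
Note that $0=:\fa_0<\fa_1<\dots<\fa_k$. Let $m_\gamma$ be the multiplicity of $\gamma$, and extend the Reeb time $\vartheta\in\R/(T_i/m_\gamma)\Z$ to a neighborhood of its image. Near $\{r_i\}\times\gamma$ set
\[
P_t=1-\cos\big(2\pi m_\gamma(\vartheta/T_i-t)\big)
\]
Cut these functions off to obtain $P_t\ge0$ on $\hW$, supported in $\{1<r<2\}$. For small $\delta>0$, the Hamiltonian $h+\delta P$ has exactly two non-constant orbits $\hat x_\gamma$ and $\check x_\gamma$ for each $\gamma$, good or bad, and they are non-degenerate \cite{CFHW}. They are the orbits of $h$ along which $P=0$ and $P=2$, respectively. They satisfy
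\[
\Act(\hat x_\gamma)=\fa_i\qquad\Act(\check x_\gamma)=\fa_i-2\delta\qquad\CZ(\hat x_\gamma)=\CZ(\gamma)+1\qquad\CZ(\check x_\gamma)=\CZ(\gamma)
\]

{\bf Borel Data.} Let $\be_0,\dots,\be_N$ be the standard basis of $\C^{N+1}$. A \emph{flow line} in $S^{2N+1}$ is a path $z(s)$ obtained by normalizing $(e^{js}z_j)_{j}$. A \emph{Borel datum of level $N$} is a family $(H_{t,z},J_{t,z})$ of Hamiltonians and compatible almost complex structures, invariant under $(t,z)\mapsto(t+\tau,e^{2\pi i\tau}z)$, such that
\begin{itemize}
\item $H_{t,z}-h$ is supported in $\{1<r<2\}$ and $J_{t,z}=J$ on $\{r\ge2\}$.
\item Near the circle $S^1\be_j$ the family depends only on $t-\arg(z_j)/2\pi$, and $H_{t,\be_j}=h+\delta P_t$.
\end{itemize}
A \emph{generator} is a pair $(j,x)$ with $0\le j\le N$ and $x=\hat x_\gamma$ or $\check x_\gamma$. It stands for the $S^1$-orbit of $(\be_j,x)$ and has degree $\CZ(x)+2j$. A \emph{Floer trajectory} is a flow line $z$ and a solution of
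\[
\partial_su+J_{t,z(s)}\big(\partial_tu-X_{H_{t,z(s)}}\big)=0
\]
that converge to an input generator as $s\to+\infty$ and to a different output generator as $s\to-\infty$. Trajectories are taken modulo $\R\times S^1$.

We always take Borel data generic, so that all trajectories are regular. We also take them \emph{small}: $J_{t,z}$ is close to a fixed structure and $H$ is $C^2$-close to $h$, by an amount depending on $N$. Flow lines spend bounded time away from the circles $S^1\be_j$, so we may require that
\[
\eta:=\max|H-h|+\sup_z\int_\R\max|\partial_sH_{t,z(s)}|\,ds<\frac14\min_i(\fa_i-\fa_{i-1})
\]
Write $\Act_s$ for the action of $H_{\cdot,z(s)}$. The energy of a solution on $[s_0,s_1]\times S^1$ then satisfies
\begin{equation}\label{eq:energy}
0\le E(u)\le\Act_{s_1}(u(s_1))-\Act_{s_0}(u(s_0))+\eta
\end{equation}
If $z$ is constant, then $E(u)$ is exactly the difference of actions.

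{\bf Borel Complexes.} The orientation line of $(j,x)$ is the determinant line of a Cauchy-Riemann operator on a plane asymptotic to $x$, as for Reeb orbits. Rotating the plane identifies these lines along the $S^1$-orbit. Spaces of flow lines modulo $S^1$ are complex manifolds and carry their complex orientations. Counting rigid trajectories gives the \emph{Borel complex} $C^N$. By \eqref{eq:energy}, the generators of period at most $T_i$ span a subcomplex $F_i$.

We use the following standard facts. See \cite[\S 2]{BO17} and \cite[\S\S 5--6]{GH}, and see also \cite{Gu,Zhao} for the local computation in (a).

\begin{proposition}[Borel Complexes]\label{prop:borel}
The following hold for small Borel data.
\begin{itemize}
\item[(a)] $F_i/F_{i-1}$ is the direct sum, over the orbits $\gamma$ of period $T_i$, of the local complexes spanned by the generators $(j,\check x_\gamma)$ and $(j,\hat x_\gamma)$. Their only non-zero differentials are
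\begin{align*}
\partial(j,\check x_\gamma)&=\pm m_\gamma\cdot(j-1,\hat x_\gamma)&&\text{if $\gamma$ is good and $j\ge1$}\\
\partial(j,\hat x_\gamma)&=\pm2\cdot(j,\check x_\gamma)&&\text{if $\gamma$ is bad}
\end{align*}
\item[(b)] Any two Borel complexes of the same level are related by a filtered continuation map. On the homology of each local complex it induces an isomorphism that preserves the local $\Z$-grading.
\item[(c)] Let $K$ be the colimit of $C^0\to C^1\to\cdots$, where each map is a continuation map followed by the inclusion induced by $S^{2N+1}\subset S^{2N+3}$. If $L<a$ is not a period and $T_i$ is the last period below $L$, then $H(F_iK)$ is the part of $SH^{+,S^1}(W;\Q)$ of action less than $L$. This is compatible with increasing $L$.
\end{itemize}
\end{proposition}

Part (c) is the definition, except that the limit over Hamiltonians is omitted. That limit is already attained at $h$, since $h$ can be deformed to a cofinal family through convex functions, and the new orbits lie above the action window in question. By (a) we have
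\[
\HGr C^N=\Bot\oplus\Top
\]
where $\Bot$ has the basis $(0,\check x_\gamma)$ and $\Top$ has the basis $(N,\hat x_\gamma)$, with $\gamma$ good. Continuation maps preserve both summands. The map $C^N\to C^{N+1}$ is an isomorphism on $\Bot$ and is zero on $\Top$.

\section{Hybrid Curves}\label{sec:hybrid}

Fix a Borel datum of level $N$. Choose an $S^1$-invariant family $J_{s,t,z}$ of tame structures for $s\le0$ that equals $J_{t,z}$ for $s\le-2$, and equals $J$ for $s\ge-1$ and on $\{r\ge2\}$.

\begin{definition}
Let $\gamma$ be a Reeb orbit of period $T<a$. A \emph{hybrid curve} from $\gamma$ to $(j,x)$ is a flow line $z$ and a continuous map $u:\R\times S^1\to\hW$, smooth on each closed half-cylinder, with
\begin{align*}
\partial_su+J\partial_tu&=0&&\text{for }s\ge0\\
\partial_su+J_{s,t,z(s)}\big(\partial_tu-X_{H_{t,z(s)}}\big)&=0&&\text{for }s\le0
\end{align*}
We require that $(z,u)$ converges to $(j,x)$ as $s\to-\infty$, and that $u$ is positively asymptotic to $\gamma$ as $s\to+\infty$, with an asymptotic marker over the basepoint of $\gamma$. Hybrid curves are taken modulo $S^1$. The circle $s=0$ is the \emph{seam}, and we write $y=u(0,\cdot)$.
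\end{definition}

The linearization in $u$ is a Cauchy-Riemann operator whose zeroth order term jumps at the seam. Its domain includes the constant sections $\partial_\sigma$ and $R$ at $+\infty$, so its index is $\CZ(\gamma)+1-\CZ(x)$ in a trivialization along $u$. Adding the variations of $z$ gives the virtual dimension
\begin{equation}\label{eq:index}
\CZ(\gamma)+2N+1-\big(\CZ(x)+2j\big)
\end{equation}

\begin{definition}
A \emph{hybrid building} is a building in the sense of \cite[\S 2]{P19}, with one input and one output, whose components are as follows. Upper vertices are genus zero curves in $\R\times Y$ with one positive end, other than trivial cylinders. One middle vertex is a hybrid curve and the others are planes in $\hW$. The lower vertices are Floer trajectories, and they form a chain that starts at the output of the hybrid curve.
\end{definition}

We give buildings the Gromov topology, defined by gluing domains and targets as in \cite[\S 2]{P19}. It is Hausdorff by the uniqueness of stable limits. Note that each negative end of an upper vertex has strictly smaller period than its positive end.

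\subsection{Estimates}
For a function $f$ on the cylinder we write $*df=f_s\,dt-f_t\,ds$, so that $d*df=\Delta f\,ds\wedge dt$. We extend $r$ by $1$ over $W$.

\begin{lemma}[Action]\label{lem:action}
Let $u:[0,\infty)\times S^1\to\hW$ be $J$-holomorphic and positively asymptotic to a Reeb orbit of period $T=T_i$. Then its boundary loop $y$ satisfies
\[
\int y^*\lambda\le T\int r(y(t))\,dt\qquad\text{and therefore}\qquad\Act_h(y)\le\fa_i
\]
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_0+(r-1)\alpha$, where $\lambda_0$ is $\lambda$ on $W$ and $\alpha$ on the end. Let $\phi(r)$ be non-decreasing, equal to $r$ near $1$, and at most $1+\varepsilon$. The form equal to $\lambda$ on $W$ and $\phi(r)\alpha$ on the end has non-negative differential on $J$-complex lines. Applying Stokes' theorem and letting $\varepsilon\to0$ gives
\[
\int y^*\lambda_0\le T
\]
Next, on $u^{-1}\{r>1\}$ set $\tilde r=e^{-Ts}\,r\circ u$ and $\tilde\alpha=u^*\alpha-T\,dt$. The Cauchy-Riemann equation gives $\tilde\alpha=*d\log\tilde r$. Let $\psi\ge0$ be smooth, non-decreasing and zero near $(-\infty,1]$. Since $\tilde r>1$ implies $r\circ u>1$, the form $\psi(\tilde r)\tilde\alpha$ extends by zero to the half-cylinder, and
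\[
d\big(\psi(\tilde r)\tilde\alpha\big)=\tilde r\,\psi'(\tilde r)\,|d\log\tilde r|^2\,ds\wedge dt+\psi(\tilde r)\,u^*d\alpha\ge0
\]
As $s\to\infty$, the function $\tilde r$ converges and $\tilde\alpha\to0$. Thus Stokes' theorem gives $\int_{s=0}\psi(\tilde r)\tilde\alpha\le0$. Letting $\psi(r)$ tend to $\max(r-1,0)$, we obtain
\[
\int y^*\big((r-1)\alpha\big)\le T\int(r(y)-1)\,dt
\]
The sum of the two inequalities is the first claim. The second follows from \eqref{eq:legendre}.
\end{proof}

\begin{corollary}\label{cor:filtered}
If there is a hybrid building from an orbit of period $T_i$ to $(j,x)$, then $(j,x)\in F_i$. Moreover, the lower halves of hybrid curves have uniformly bounded energy, and every hybrid curve satisfies
\begin{equation}\label{eq:positive}
\int y^*\lambda\ge\fa_1-3\eta>0
\end{equation}
\end{corollary}

\begin{proof}
Consider a hybrid curve from an orbit of period $T_i$ to a generator of period $T_l$. By \eqref{eq:energy} and Lemma \ref{lem:action},
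\[
\fa_l-2\eta+E(u|_{s\le0})\le\Act_0(y)\le\fa_i+\eta
\]
This bounds the energy and shows that $l\le i$. It gives \eqref{eq:positive} because $H\ge-\eta$. The other components of a building do not increase the period.
\end{proof}

The next estimate prevents the Hamiltonian part of a curve from escaping into the symplectization.

\begin{lemma}[Confinement]\label{lem:confinement}
Let $u$ be a hybrid curve from an orbit of period $T<a$. Then
\[
\log r(u(s,t))\le\log2+\frac{aT}{a-T}+T\max(s,0)
\]
\end{lemma}

\begin{proof}
Let $f=\max(\log(r\circ u/2),0)$. On $\{f>0\}$ the equation gives $*df=u^*\alpha-a\mathbf 1_{s<0}\,dt$. So on this set we have the identity of distributions
\[
\Delta f\,ds\wedge dt=u^*d\alpha+a\,\delta_0(s)\,ds\wedge dt
\]
where $\delta_0$ is the Dirac measure. Both terms are non-negative, because $X_H=aR$ lies in the kernel of $d\alpha$. Hence $f$ is subharmonic on the whole cylinder. It vanishes for $s\ll0$ and is $Ts+O(1)$ for $s\gg0$, so the measure $\mu=\Delta f$ has total mass $T$. It follows that
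\[
U=\{t:f(0,t)>0\}\qquad\text{has length at most }T/a
\]
In the coordinate $\zeta=e^{2\pi(s+it)}$, the function $f$ is subharmonic on $\C$, vanishes near $0$ and grows logarithmically. Let $m(s)=\int f(s,t)\,dt$. The Riesz and Jensen formulas give
\[
f(\zeta)=\frac1{2\pi}\int\log|1-\zeta/\zeta'|\,d\mu(\zeta')\qquad\text{and}\qquad m(s)=\frac1{2\pi}\int\log^+|\zeta/\zeta'|\,d\mu(\zeta')
\]
Since $\log|1-w|\le\log^+|w|+\log2$, we have $f(s,t)\le m(s)+T$. Integrating over $U$ gives $m(0)\le(T/a)(m(0)+T)$, so $m(0)+T\le aT/(a-T)$. The lemma follows because $m$ is non-decreasing with slope at most $T$.
\end{proof}

\subsection{Compactness}
We now identify the limits of hybrid curves.

\begin{proposition}[Compactness]\label{prop:compact}
The space of all hybrid buildings from $\gamma$ to $(j,x)$ is compact.
\end{proposition}

\begin{proof}
The other components of a building are covered by the usual compactness theorems. So consider a sequence of hybrid curves $(z_\nu,u_\nu)$, and assume that $z_\nu(0)$ converges.

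By Lemma \ref{lem:confinement}, for each $S>0$ the images of $\{s\le S\}$ lie in a fixed set $\{r\le r_S\}$. Apply Stokes' theorem on $s\ge0$ to $\phi(r)\alpha$, where $\phi$ is non-decreasing, equal to $r$ for $r\le r_S$ and at most $2r_S$. With \eqref{eq:positive}, this bounds the $d\lambda$-area of $[0,S]\times S^1$ by $2r_ST$. The energy on $s\le0$ is bounded by Corollary \ref{cor:filtered}. Near the seam, the pair $(u_\nu(-s,t),u_\nu(s,t))$ solves a Floer equation with boundary on the diagonal, which is an exact Lagrangian. By exactness there are no sphere or disk bubbles. So a subsequence converges in $C^\infty_{\rm loc}$ on each closed half-cylinder to a solution $u$.

By Floer compactness, the lower halves converge to $u|_{s\le0}$ followed by a chain of trajectories. All loops involved have action at least $\fa_1-2\eta>0$, so no constant orbit appears.

The upper halves are $J$-holomorphic and converge smoothly near their boundary. By Stokes' theorem they have bounded Hofer energy. We apply SFT compactness \cite{BEHWZ}, whose proof is local in the domain and is unaffected by a boundary circle near which the sequence already converges. The limit is a possibly nodal genus zero building with a single positive end, and it contains $u|_{s\ge0}$. The puncture of $u$ at $s=+\infty$ is not removable, since otherwise Stokes' theorem would give $\int y^*\lambda\le0$, contrary to \eqref{eq:positive}. Every other non-constant component has a positive puncture by exactness. Following positive punctures upward from any such component leads to the unique positive end. Since the genus is zero, no component has two positive punctures and there are no nodes. After forgetting trivial cylinders and levels as in \cite{P19}, the limit is a hybrid building.
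\end{proof}

\subsection{The Leading Term}
Lemma \ref{lem:action} is sharp, and the case of equality can be found by hand.

\begin{proposition}[Leading Term]\label{prop:leading}
Let $\gamma$ and $\gamma'$ have the same period $T=T_i$. If $\gamma\ne\gamma'$, there is no hybrid building from $\gamma$ to $(N,\hat x_{\gamma'})$. If $\gamma=\gamma'$, there are exactly $m_\gamma$. They are regular hybrid curves of index zero that differ only in the asymptotic marker.
\end{proposition}

\begin{proof}
{\bf Uniqueness.} A flow line that tends to $S^1\be_N$ as $s\to-\infty$ is constant. So we may take $z=\be_N$ on the hybrid curve and on every trajectory in the building. The Hamiltonian is then $H=h+\delta P\ge h$. Let $T_l\le T_i$ be the period at the positive end of the hybrid curve $u$. By Lemma \ref{lem:action},
\[
\fa_i=\Act_H(\hat x_{\gamma'})\le\Act_H(y)\le\Act_h(y)\le\fa_l\le\fa_i
\]
Equality holds throughout. Hence the building has no other component, and $u(s,t)=\hat x_{\gamma'}(t)$ for $s\le0$. The upper half of $u$ has the same boundary loop as a trivial half-cylinder over $\gamma'$, so it equals that half-cylinder by unique continuation. Thus $\gamma=\gamma'$. Conversely, this map is a hybrid curve, and it has $m_\gamma$ choices of marker.

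{\bf Regularity.} The index is zero by \eqref{eq:index}, so it suffices to show that the kernel vanishes. For $s\ge0$, translate the target by $-Ts$ in the $\sigma$-direction. The Cauchy-Riemann equation becomes Floer's equation for the Hamiltonian $Tr$, and $u$ becomes the constant solution $\hat x_\gamma$. Let $Q_+$ and $Q_-$ be the Hessians of $\Act_{Tr}$ and $\Act_H$ at this common critical point. By \eqref{eq:legendre}, the difference $\Act_{Tr}-\Act_H=\int(H-Tr)\,dt$ has a minimum there. Therefore $Q_+\ge Q_-$.

Let $w$ be in the kernel. On the half-cylinder $\pm s\ge0$, the linearized equation gives
\[
\frac d{ds}Q_\pm(w(s))=2\int|\partial_sw|^2\,dt
\]
As $s\to-\infty$ we have $w\to0$. As $s\to+\infty$, $w$ converges to a combination of $\partial_\sigma$ and $R$, which lies in the kernel of $Q_+$. Hence $Q_+(w(0))\le0\le Q_-(w(0))$. Both values must be zero. So $\partial_sw=0$ everywhere and $w=0$.
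\end{proof}

\section{Virtual Counts Of Hybrid Curves}\label{sec:virtual}

Consider the class of trees that describe the following four kinds of objects, with all periods less than $a$.
\begin{itemize}
\item[(i)] Holomorphic buildings in $\R\times Y$.
\item[(ii)] Holomorphic buildings in $\hW$, which have no output.
\item[(iii)] Broken Floer trajectories.
\item[(iv)] Hybrid buildings.
\end{itemize}
We treat the generators $(j,x)$ as good simple orbits at a negative end, and we label hybrid and Floer vertices by their index. These are then trees of the kind in Section \ref{sec:contact}, and the class is closed under degenerations and subtrees. Types (i) and (ii), with Pardon's atlases, form a moduli system on which $\theta$ is defined. In this section we prove the following.

\begin{proposition}\label{prop:system}
The spaces {\rm(i)--(iv)} form a moduli system that extends Pardon's system on {\rm(i)} and {\rm(ii)}.
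\end{proposition}

Property (M1) follows from the definition of buildings and from Proposition \ref{prop:compact}. We must construct the atlases and check their local structure.

\subsection{Thickenings}
Trees of type (iii) get no thickening data. For type (iv) we use Pardon's data for a cobordism tree with two external edges \cite[\S 3]{P19}. Such a datum $\beta$ consists of
\begin{itemize}
\item an integer $n_\beta\ge1$ and a finite-dimensional representation $E_\beta$ of the symmetric group $S_{n_\beta}$,
\item a closed codimension two submanifold with boundary $D_\beta\subset\hW$,
\item an equivariant linear map $\nu_\beta$ from $E_\beta$ to the fiberwise $(0,1)$-forms on $\overline{\mathcal C}_{0,2+n_\beta}\times\hW$ with values in $T\hW$, vanishing near the nodes and the two external points.
\end{itemize}
Here $\overline{\mathcal C}$ is the universal curve. Both $D_\beta$ and $\nu_\beta$ are translation invariant near infinity, so they also make sense on $\R\times Y$.

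Given a hybrid building, discard its Floer trajectories and regard the domain of the hybrid curve as a sphere with special points $s=\pm\infty$. The result is a nodal curve $C$ with two external points. Let $C^+\subset C$ be the complement of the disk $\{s<0\}$. We call the building \emph{$\beta$-admissible} if its restriction to $C^+$ meets $D_\beta$ in exactly $n_\beta$ points, transversely and away from the seam and from $\partial D_\beta$, and these points stabilize $C$. We also require that $D_\beta$ avoids, near infinity, the cylinders over the Reeb orbits of the building. An ordering of the intersection points then gives a map $\phi_\beta:C\to\overline{\mathcal C}_{0,2+n_\beta}$.

Let $I$ be a finite set of thickening data for subtrees of $\sT$, and let $E_I=\bigoplus_{\beta\in I}E_\beta$. The thickened space $\Mbar(\sT)_I$ consists of buildings that are $\beta$-admissible on the subtree of each $\beta\in I$, together with orderings and a vector $\rho\in E_I$. On the upper components, the planes and the upper half of the hybrid curve, the equation is replaced by
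\begin{equation}\label{eq:thickened}
\Big(du+\sum_{\beta\in I}\nu_\beta(\rho_\beta)(\phi_\beta,u)\Big)^{0,1}=0
\end{equation}
where each term acts on its own subtree. The lower half of the hybrid curve and the Floer trajectories are not perturbed. A point is \emph{regular} if the linearized equation is surjective when the map, the domain, the flow lines and $\rho$ all vary.

The Kuranishi maps are the projections to the $E_\beta$. For $I\subset I'$, forgetting orderings identifies the locus $\rho_{I'\setminus I}=0$, modulo the symmetric groups, with the open set in $\Mbar(\sT)_I$ where the additional data are admissible. This gives the formal axioms of an implicit atlas. Compatibility with strata and products holds because each datum refers only to its own subtree. It remains to prove the covering, openness and submersion axioms, and (M3).

\begin{lemma}[Covering]\label{lem:covering}
Every hybrid building is a regular point of some $\Mbar(\sT)_{\{\beta\}}$.
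\end{lemma}

\begin{proof}
Each unstable upper component has a point where its projection to $Y$ is an immersion. Each plane, and the upper half of the hybrid curve, has an immersed point. So we can stabilize $C$ with small transverse disks of codimension two, as in \cite[\S 3]{P19}. Generic disks miss the image of the seam, which is one-dimensional. Then $\phi_\beta$ identifies $C$ with a fiber of the universal curve. Hence we can choose $\nu_\beta$ to realize any finite-dimensional space of forms supported in the interior of $C^+$ away from the special points.

Such forms span the cokernel on each component of $C$. Indeed, an element of the dual cokernel that annihilates all of them vanishes on an open set. It solves a Cauchy-Riemann equation with bounded zeroth order term, also across the seam, so it vanishes by the similarity principle. The Floer trajectories are already regular.
\end{proof}

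\subsection{Necks}
Our buildings contain both Reeb necks and Floer necks, so we give a proof of gluing that treats them together. It uses boundary value problems on long cylinders, in the manner of Kronheimer-Mrowka \cite[\S 18]{KM}.

Near a Reeb orbit of period $T$, choose coordinates $(\sigma,\vartheta,\cdot)\in\R\times\R\times\R^{2n-2}$ with $R=\partial_\vartheta$ and $\xi=\ker d\vartheta$ along the orbit. Write $u=(Ts,Tt,0)+w$. Near a generator $(j,x)$, the phase $\tau=\arg(z_j)/2\pi$ is constant along flow lines, and we let $w$ be the expression of $u$ in coordinates centered at $x(t-\tau)$. In both cases the equation has the form
\begin{equation}\label{eq:neck}
\partial_sw+\mathbf Aw=M(t,w,\tau)\cdot(\partial_tw,\pi w)\qquad\text{with $M$ smooth and }M(t,0,0)=0
\end{equation}
Here $\mathbf A$ is the self-adjoint asymptotic operator. In the Reeb case $\tau$ is absent, $\pi$ is the projection to $\R^{2n-2}$, and $\ker\mathbf A$ consists of the constants in $\ker\pi=\R^2$. In the Floer case $\pi$ is the identity and $\ker\mathbf A=0$. Let $\Pi_+,\Pi_-,\Pi_0$ be the spectral projections of $\mathbf A$.

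Let $Z_\ell=[0,\ell]\times S^1$, and let $Z_\infty$ be the disjoint union of a positive and a negative half-cylinder. Let $d(s)$ be the distance to the boundary, and fix $\kappa>0$ small compared with the spectral gap of $\mathbf A$. Let $X_\ell$ be the space of maps on $Z_\ell$ with finite norm
\[
|c|+\|e^{\kappa d}(w-c)\|_{H^6}
\]
where $c=\Pi_0w(\ell/2)$ if $\ell$ is finite, and $c\in\ker\mathbf A$ is the common limit of the two halves if $\ell=\infty$. The \emph{boundary data} of a solution are
\[
b=\big(\Pi_+w(0),\ \Pi_-w(\ell),\ c,\ \tau\big)
\]
where boundary values are measured in $H^{11/2}(S^1)$.

\begin{lemma}[Necks]\label{lem:neck}
For $1\le\ell\le\infty$ and all small $b$, equation \eqref{eq:neck} has a unique small solution $w_\ell(b)\in X_\ell$ with boundary data $b$. The meaning of small is independent of $\ell$. The pair of boundary values $\tr_\ell(b)$ is smooth in $b$, and both $\tr_\ell(b)$ and its derivative in $b$ are continuous in $(\ell,b)$, including at $\ell=\infty$.
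\end{lemma}

\begin{proof}
The linear map $w\mapsto((\partial_s+\mathbf A)w,\Pi_+w(0),\Pi_-w(\ell),c)$, with first entry in the weighted space $H^5$, has an inverse that is bounded uniformly in $\ell$. To see this, expand in eigenfunctions. Integrate the positive modes from $0$, the negative modes from $\ell$ and the zero modes from the middle. After conjugation by the weight, all of the integral kernels decay exponentially at a rate independent of $\ell$. Local elliptic estimates then control the higher derivatives.

In the right side of \eqref{eq:neck}, the factor $(\partial_tw,\pi w)$ depends only on $w-c$. So the right side is a smooth map of $(w,\tau)$ into the weighted space $H^5$. It vanishes to second order at the origin, and its derivatives are bounded uniformly in $\ell$. The inverse function theorem gives $w_\ell(b)$, with uniform $C^2$ bounds in $b$. Continuity at finite $\ell$ follows by rescaling the interval.

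For $\ell\to\infty$, cut off the two halves of $w_\infty(b)-c$ near the middle of $Z_\ell$ and add $c$. The result has boundary data $b$ and boundary values $\tr_\infty(b)$. Measured with the weight $\kappa/2$, it solves \eqref{eq:neck} up to an error $O(e^{-\kappa\ell/4})$. The uniform inverse function theorem for that weight shows that $\tr_\ell\to\tr_\infty$ uniformly. The $C^2$ bounds upgrade this to $C^1$ convergence on a smaller ball.
\end{proof}

On a Floer neck the flow line is explicit, since $z_i/z_j$ is multiplied by $e^{(i-j)s}$. It is determined by $\tau$, the ratios with $i<j$ at $s=0$ and the ratios with $i>j$ at $s=\ell$. We add these ratios to $b$ and the endpoints of $z$ to $\tr_\ell$, and the lemma remains true. External ends are described by one half of the case $\ell=\infty$.

\subsection{Gluing}
The next statement gives the openness and submersion axioms, and (M3).

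\begin{proposition}[Local Structure]\label{prop:gluing}
Let $\sT$ be of type {\rm(iii)} or {\rm(iv)} and let $I\subset I'$. Let $\bu_0\in\Mbar(\sT)_{I'}$ be a building of type $\sT'$ with $\rho_{I'\setminus I}=0$, whose image in $\Mbar(\sT)_I$ is regular. Then $\bu_0$ has a neighborhood of regular points that is homeomorphic, for some $d$, to a neighborhood of $(\infty,0,0)$ in
\[
G_{\sT'/\sT}\times E_{I'\setminus I}\times\R^d
\]
The homeomorphism respects the stratifications, the maps to $E_{I'\setminus I}$ and the orientations.
\end{proposition}

\begin{proof}
{\bf Step 1: Domains.} Stabilize the upper components and the planes by adding marked points, constrained to small transverse slices of codimension two. On upper components take the slices to be translation invariant. Each of these components has an affine coordinate $\zeta_v$ with the positive puncture at $\infty$, normalized by placing two other special points at $0$ and $1$. On the hybrid curve take $\zeta_v=e^{2\pi(s+it)}$. Let $p$ denote the positions of the remaining special points. We glue along a Reeb edge $e:v\to v'$, whose puncture on $v$ is at $p_e$, by
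\[
\zeta_v=p_e+q_e\zeta_{v'}
\]
Then $(p,q)$ are the usual local coordinates on Deligne-Mumford space, with $\zeta=0,1$ on the hybrid curve regarded as marked. The gluing maps are affine, so the coordinate of the hybrid curve extends over the glued component and still has the positive puncture at $\infty$. In particular, gluing does not move the seam or reparametrize the lower half. Write
\[
q_e=q_e^0\exp(-2\pi g_e/T_e+\upsilon_e)\qquad\text{with $\upsilon_e\in\C$ small}
\]
Here $T_e$ is the period at $e$. The constant $q_e^0$ is chosen so that, for $\upsilon_e=0$, the asymptotic cylinders of $\bu_0$ on the two sides agree after a relative translation by $g_e$, in accordance with the matching of $\bu_0$ at $e$. On a Floer edge, $g_e$ is the relative shift in $s$ and we set $T_e=1$.

Fix the $S^1$-symmetry by requiring that $z\to\be_j$ at the output. To fix translations, choose a \emph{height function} for each upper or lower vertex that vanishes on our representative of $\bu_0$. For an upper vertex use $\sigma\circ u$ at a fixed value of $\zeta_v$. For a lower vertex use a function of $(u(0,t_0),z(0))$ with positive derivative under translation.

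{\bf Step 2: The Equation.} Cut $\bu_0$ into compact \emph{thick pieces}, necks and ends. Cut far enough out that Lemma \ref{lem:neck} applies, and that for all nearby buildings the necks and ends miss the $D_\beta$ and the supports of the perturbations. As $(p,\upsilon)$ varies, the thick pieces form a smooth family of surfaces with parametrized boundary, which we trivialize. The neck at $e$ is attached without twisting and has length $\ell_e=g_e/T_e-\text{const}$.

Let $\Xi$ denote the following variables: the parameters $(p,\upsilon)$; maps of class $H^6$ on the thick pieces that send the added points to their slices; the values $z(0)$ on the hybrid and lower vertices; the boundary data of the necks and ends; and $\rho\in E_{I'}$. On the hybrid piece the map is $H^6$ on each side of the seam, with equal boundary values. Define $\F(g,\Xi)$ to consist of
\begin{itemize}
\item the left sides of \eqref{eq:thickened} and of Floer's equation on the thick pieces,
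\item the differences between the boundary values of the thick pieces and the corresponding $\tr_{\ell}(b)$,
\item the height functions.
\end{itemize}
An upper piece $v$ is understood to be translated up by $g_v$. The data are translation invariant there, and the neck lengths compensate for the translations. So $g$ enters $\F$ only through the maps $\tr_{\ell_e}$ and through the dependence of $\phi_\beta$ on $q$. On the thick pieces, $\phi_\beta$ depends smoothly on $(p,q,\upsilon)$ and on the intersection points with $D_\beta$. These points are $C^1$ functions of an $H^6$ map, by transversality. By Lemma \ref{lem:neck}, $\F$ is therefore $C^1$ in $\Xi$, and $\F$ and $d_\Xi\F$ are continuous in $(g,\Xi)$ up to $g=\infty$.

{\bf Step 3: The Zero Set.} Let $\widetilde\F$ be $\F$ with the height functions omitted. The linearized equation on each neck or end is uniquely solvable with prescribed boundary data. Eliminating these equations shows that $d_\Xi\widetilde\F$ at $\bu_0$ has the same kernel and cokernel as the linearized operator of $\bu_0$. In this identification, the requirement that the two halves of a neck have the same $c$ determines $\upsilon_e$, and the requirement that they have the same $\tau$ determines the relative $S^1$-rotation. The translations of the upper and lower vertices lie in the kernel, and the height functions are independent on them. Hence $d_\Xi\F$ is Fredholm and surjective, even with $\rho_{I'\setminus I}$ held fixed. By the implicit function theorem with parameters, $\F^{-1}(0)$ is locally homeomorphic to $G_{\sT'/\sT}\times E_{I'\setminus I}\times\R^d$ over the first two factors.

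{\bf Step 4: The Moduli Space.} A zero of $\F$ assembles into a building that is continuous across each cutting circle and solves the equation on both sides. By elliptic regularity it is smooth away from the seam. Markers, matchings and orderings are carried along by continuity. We obtain a continuous map $\F^{-1}(0)\to\Mbar(\sT)_{I'}$. Its values near $\bu_0$ are regular, since surjectivity of $d_\Xi\F$ is an open condition.

Conversely, consider buildings that converge to $\bu_0$. Their intersections with the slices determine $(p,q)$. The vanishing of the height functions determines $g$. These determine $\upsilon_e$ on the glued edges, and the asymptotic constants determine it on the others. The thick pieces converge smoothly. On the necks we use exponential decay on long cylinders of small energy, proved in \cite{HWZ} for Reeb necks and in \cite[\S 2.7]{Sa} for Floer necks. Since $\kappa$ is small, it bounds $w-c$ and its derivatives by a uniform multiple of $e^{-2\kappa d(s)}$. Together with smooth convergence near the two boundary circles, this shows that $\upsilon_e\to0$ and that $w$ is small in $X_{\ell_e}$. By the uniqueness in Lemma \ref{lem:neck}, each building close to $\bu_0$ comes from exactly one zero of $\F$ close to the given one. Since $\F^{-1}(0)$ is locally compact and the moduli space is Hausdorff, our map is a homeomorphism near $\bu_0$.

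{\bf Step 5: Orientations.} The kernels of $d_\Xi\widetilde\F$ form a vector bundle over $\F^{-1}(0)$ that is continuous across all strata. Each fiber is the tangent space to the thickened buildings of a fixed type, before dividing by translations. Its orientation line is $\oo_{\rm in}\otimes\oo_{\rm out}^\vee\otimes\oo_{E_{I'}}$, because the variations of domains and flow lines are complex. Continuity in this bundle means convergence of kernel elements on the thick pieces. This property characterizes, up to homotopy, the linear gluing isomorphism by which the orientation lines of different strata are compared. Finally, changing the height of a vertex with $g$ fixed gives the same building as keeping its height zero and moving that vertex by changing $g$. So the translation directions of the glued vertices are carried to the corresponding coordinate directions of $G_{\sT'/\sT}$. This is the compatibility required in (M3).
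\end{proof}

Lemma \ref{lem:covering} and Proposition \ref{prop:gluing} complete the proof of Proposition \ref{prop:system}.

\subsection{The Chain Map}
Filter $LC^a$ by letting $F_i$ be spanned by the good orbits of period at most $T_i$. Then $\HGr LC^a$ has the good orbits as a basis. In the rest of the proof we grade $LC^a$ by $\CZ$.

\begin{proposition}\label{prop:map}
For every Borel datum of level $N$ there is a filtered chain map $\Psi:LC^a\to C^N$ of degree $2N+1$ such that the composition
\[
\HGr LC^a\to\HGr C^N\to(\HGr C^N)/\Bot\qquad\text{is an isomorphism}
\]
\end{proposition}

\begin{proof}
By Proposition \ref{prop:system} and Theorem \ref{thm:pardon}(c), the given datum $\theta$ extends to the trees (i)--(iv). The counts of types (i) and (ii) are unchanged. Those of type (iii) give the differential of $C^N$ by Theorem \ref{thm:pardon}(a), since Floer trajectories are regular. Let $\Q\oplus C^N$ be the dg-algebra in which $C^N$ has square zero. The counts of planes and of hybrid curves define an algebra map
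\[
\Phi=\epsilon+\Psi:A^a\to\Q\oplus C^N
\]
The master equations for trees with no output and with one output say that $\Phi$ is a chain map. It sends $\ker\epsilon$ to $C^N$ and $(\ker\epsilon)^2$ to zero. So it descends to a chain map $\Psi:LC^a\to C^N$. The degree is given by \eqref{eq:index}, and $\Psi$ is filtered by Corollary \ref{cor:filtered}.

Let $\gamma$ and $\gamma'$ be good orbits of the same period. By Proposition \ref{prop:leading} and Theorem \ref{thm:pardon}(a), the coefficient of $(N,\hat x_{\gamma'})$ in $\Psi(\gamma)$ vanishes if $\gamma\neq\gamma'$. If $\gamma=\gamma'$, it is a non-zero multiple of the signed count of $m_\gamma$ points. These points have the same sign, because rotating the marker acts trivially on the orientation line of a good orbit. So the composition in the statement is diagonal with non-zero entries.
\end{proof}

\section{Proof Of The Main Theorem}\label{sec:proof}

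Fix a slope $a$, and let $K$ be the colimit in Proposition \ref{prop:borel}(c). We connect $LC^a$ to $K$ by filtered equivalences and then let $a$ tend to infinity.

{\bf Step 1: The Bottom Classes.} We have $\HGr K=\Bot$, which is finite-dimensional. By Lemma \ref{lem:finite}, for some $N\ge1$ there is a filtered equivalence $K_0\to K$ that factors through $C^{N-1}$. The map $C^{N-1}\to C^N$ kills $\Top$. Thus
\[
\jmath:K_0\to C^{N-1}\to C^N\qquad\text{maps $\HGr K_0$ isomorphically onto }\Bot
\]

{\bf Step 2: Doubling The Level.} Choose a small Borel datum of level $2N+1$, with complex $C$. The two spheres
\[
\{z_{N+1}=\dots=z_{2N+1}=0\}\qquad\text{and}\qquad\{z_0=\dots=z_N=0\}
\]
are invariant under the flow, and each contains all flow lines between its critical circles. The restrictions of the datum to them are Borel data of level $N$, with complexes $C'$ and $C''$. Here $C'$ is the subcomplex of $C$ spanned by the generators with $j\le N$, and $C''$ is the quotient $C/C'$ with degrees lowered by $2N+2$. The remaining block of the differential of $C$ is a filtered chain map
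\[
B:C''\to C'\qquad\text{of degree }2N+1
\]
The generator $(0,\check x_\gamma)$ of $C''$ is the generator $(N+1,\check x_\gamma)$ of $C$. For good $\gamma$, Proposition \ref{prop:borel}(a) shows that $B$ sends it to $\pm m_\gamma(N,\hat x_\gamma)$ on the associated graded complex. So $B$ maps $\Bot\subset\HGr C''$ isomorphically onto $\Top\subset\HGr C'$.

{\bf Step 3: Comparison.} Compose $\jmath$ with continuation maps to get $\jmath':K_0\to C'$ and $\jmath'':K_0\to C''$. Both map $\HGr K_0$ isomorphically onto $\Bot$. Let $Z$ be the filtered mapping cone of $\jmath'$, with its inclusion $\iota:C'\to Z$. The long exact sequence of the cone gives
\[
\HGr Z=(\HGr C')/\Bot
\]
Apply Proposition \ref{prop:map} to the datum of $C'$. By that proposition and Step 2, all three maps in the diagram
\[
LC^a\xrightarrow{\ \iota\circ\Psi\ }Z\xleftarrow{\ \iota\circ B\circ\jmath''\ }K_0\longrightarrow K
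\]
are filtered equivalences. The first two both have degree $2N+1$ and the last has degree zero. We obtain isomorphisms $H(F_iLC^a)\simeq H(F_iK)$ that preserve the $\CZ$-grading and commute with the inclusions $F_i\subset F_{i+1}$.

{\bf Step 4: Large Slope.} By Proposition \ref{prop:borel}(c), this proves the filtered statement of Theorem \ref{thm:main} in the range $L<a$. Both filtered homologies are finite-dimensional for finite $L$, and they change only when $L$ crosses one of the periods, which form a discrete set. Since $a$ is arbitrary, Lemma \ref{lem:truncation} gives compatible isomorphisms for all finite $L$ and for the colimit $L=\infty$. Passing from $\CZ$ to the grading of $A$ gives the shift by $n-3$.

Finally, $\epsilon$ vanishes on orbits that are not contractible in $W$. So all of the complexes and maps above split over the free homotopy classes of loops in $W$, and Lemmas \ref{lem:finite} and \ref{lem:truncation} can be applied in each class. This proves Theorem \ref{thm:main}. \qed

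\section{Applications}\label{sec:applications}

\subsection{From Floer Theory To Contact Homology}
The invariance of $SH^{+,S^1}$ \cite{BO17,Gu} answers the question about fillings in \cite[\S 3.2]{Ch}, at the level of isomorphism classes.

\begin{corollary}[Invariance]
The action-filtered linearized contact homology of $(W,\lambda)$ is independent of $(J,\theta)$ up to isomorphism. The isomorphism class of the total group $LCH(W)$ depends only on the Liouville homotopy class of $W$.
\end{corollary}

The exact sequence of \cite{BO09} also holds without transversality hypotheses, as does the resulting computation for domains with vanishing symplectic homology. We state both in the $\Z$-graded case.

\begin{corollary}[Gysin Sequence]
Let $W$ be a Liouville domain of dimension $2n$ with trivialized canonical bundle. Then there is an exact sequence
\[
\cdots\to SH^+_{l-n+3}(W;\Q)\to LCH_l(W)\to LCH_{l-2}(W)\to SH^+_{l-n+2}(W;\Q)\to\cdots
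\]
If $SH(W;\Q)=0$, for example if $W$ is a subcritical Weinstein domain, then
\[
LCH_l(W)\simeq\bigoplus_{j\ge0}H_{l+2-2j}(W,\partial W;\Q)
\]
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{thm:main} and the Gysin triangle \cite[Thm 1.3]{BO17}. If $SH(W;\Q)=0$, then $SH^{S^1}(W;\Q)=0$ by the spectral sequence in the same theorem. The tautological triangle \cite[(1.1)]{BO17} then gives $SH^{+,S^1}_*(W)\simeq H^{S^1}_{*+n-1}(W,\partial W)$, where $S^1$ acts trivially.
\end{proof}

\subsection{From Contact Homology To Floer Theory}
Theorem \ref{thm:main} also shows that, up to the grading shift, the invariant of \cite{Ch} contains $SH^{+,S^1}(W;\Q)$ for every Liouville filling $W$. Independence of the filling is usually deduced from index conditions on Reeb orbits (cf. \cite[\S 4]{BO17} and \cite{La}). We can now deduce it from a condition on the full contact homology $CH(Y,\xi)=H(A)$ alone. Fix a trivialization of the canonical bundle of $\xi$, so that $CH(Y,\xi)$ is $\Z$-graded. Call a Liouville filling \emph{graded} if it carries an extension of this trivialization.

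\begin{corollary}[Independence Of The Filling]
Suppose that $CH_l(Y,\xi)=0$ for $l<0$. Then for graded fillings $W$, the graded vector space $SH^{+,S^1}(W;\Q)$ depends only on the induced ring map $CH_0(Y,\xi)\to\Q$. In particular, if also $CH_0(Y,\xi)=\Q$, then it is the same for all graded fillings.
\end{corollary}

\begin{proof}
Let $W$ and $W'$ induce the same map on $CH_0$. After Liouville homotopies, they induce the same non-degenerate contact form on $Y$. By Theorem \ref{thm:pardon}(c), we can choose their data to agree on $\R\times Y$. So they define $\Z$-graded augmentations $\epsilon$ and $\epsilon'$ of the same dg-algebra $A$, which is Sullivan \cite[\S 3.1]{Ch}.

We construct a quasi-isomorphism $\phi:A'\to A$ from a Sullivan algebra with generators in non-negative degrees. Start with the free algebra on cycles that represent a basis of $H(A)$. Then repeatedly adjoin generators to kill the kernel on homology, and take the union. No generator of negative degree is ever needed.

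Every element of degree zero in $A'$ is a cycle, so a graded augmentation of $A'$ is determined by its effect on $H_0$. Thus $\epsilon\circ\phi=\epsilon'\circ\phi$. A quasi-isomorphism of pointed Sullivan algebras induces an isomorphism on linearized homology \cite[\S 2.3]{Ch}. Hence $LCH(W)\simeq LCH(W')$, and Theorem \ref{thm:main} completes the proof.
\end{proof}

\end{document}
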